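\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\m}{\mathfrak m}
\newcommand{\tH}{\widetilde H}
\newcommand{\St}{\mathrm{St}}
\newcommand{\HT}{\mathrm{HT}}
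\newcommand{\Fl}{\mathscr F\ell}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[A higher congruence subgroup property]{A higher congruence subgroup property for Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field of degree $g$ and let $\ell$ be any prime. We prove that $\SL_2(\A_{F,f})$ acts trivially on the mod $\ell$ cohomology of the tower of Hilbert modular varieties in every degree below $g$. This includes the places above $\ell$: completed cohomology mod $\ell$ is finite in these degrees. The range is optimal. The proof compares the behaviour of a single Chern class at two different primes, and uses no Galois representations.

As applications, we remove the large image hypothesis from the vanishing theorem of Caraiani--Tamiozzo, compute rational completed cohomology below the middle degree, and obtain polylogarithmic bounds for the torsion in the homology of principal congruence subgroups in that range.
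\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of results}

Below the middle degree, the cohomology of a Shimura variety is expected to be degenerate, even with torsion coefficients. One form of this expectation is that only Eisenstein systems of Hecke eigenvalues occur there. Another, due to Calegari--Emerton \cite{CE12}, is that completed cohomology in these degrees is a small representation. For Hilbert modular varieties we prove a statement which contains both.

Let $F$ be a totally real field of degree $g\geq2$ and put $G:=\Res_{F/\Q}\GL_2$. For $K\subset G(\A_f)$ neat, let $Sh_K(G)$ be the Hilbert modular variety of level $K$ over $\bar\Q$; it has dimension $g$. For $\ell>2$, each maximal ideal $\m$ of the spherical Hecke algebra in the support of $H^*(Sh_K(G),\F_\ell)$ has an associated semisimple Galois representation $\bar\rho_\m$. Improving on Dimitrov \cite{Dim}, Caraiani and Tamiozzo \cite[Theorem 7.1.1]{CT} showed that $\m$ occurs only in degree $g$ if $\bar\rho_\m$ has non-solvable image. Their argument needs a totally split prime above which $\bar\rho_\m$ is generic at every place. Hamann--Lee \cite{HL} and Yang--Zhu \cite{YZ} have since allowed unramified primes which are not split.

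The results on completed cohomology concern rational coefficients. Continuing work of Lan--Pan \cite{LP}, Pan \cite{Pan} proved that in degree $i<g$ its dual has codimension at least $3(g-i)$ over the Iwasawa algebra of the adjoint group, which has dimension $3g$. Jiang--Pan \cite{JP} proved that these degrees do not contain the eigensystem of a strongly irreducible Galois representation having distinct Sen weights at some embedding.

Write $\Gamma(N)\subset\SL_2(\cO_F)$ for the principal congruence subgroup of level $N$. Our main result has no hypothesis on $\ell$, on the level, or on Hecke eigenvalues.

\begin{theorem}\label{A}
Let $\ell$ be any prime and let $i<g$.
\begin{enumerate}
\item The group $\SL_2(\A_{F,f})$ acts trivially on $\varinjlim_K H^i(Sh_K(G),\F_\ell)$.
\item For every congruence subgroup $\Gamma\subset\SL_2(\cO_F)$ and every prime $p$, including $p=\ell$, the group $\varinjlim_m H^i(\Gamma\cap\Gamma(p^m),\F_\ell)$ is finite.
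\end{enumerate}
Both assertions are false for $i=g$.
\end{theorem}

\begin{rem}\leavevmode
\begin{enumerate}
\item For $i=0$ this is strong approximation, and for $i=1$ it follows from Serre's solution of the congruence subgroup problem \cite{Ser}. Theorem~\ref{A} extends these statements to all degrees below the real rank. Calegari--Emerton \cite{CE16} proved an analogue for $\SL_n$ in the stable range.
\item Let $\bar\Gamma$ be the closure of $\Gamma$ in $\SL_2(\A_{F,f})$ and let $M$ be a finite smooth $\F_\ell[\bar\Gamma]$-module. The theorem and the Hochschild--Serre spectral sequence give a vanishing criterion without Hecke operators: if $i<g$ and $H^j(\bar\Gamma,M)=0$ for all $j\leq i$, then $H^i(\Gamma,M)=0$.
\end{enumerate}
\end{rem}

The places away from $\ell$ give the following strengthening of \cite[Theorem 7.1.1]{CT}. Here $T_v$ and $S_v$ are the usual Hecke operators, $\mathbf Nv$ is the norm of $v$, and $\epsilon$ is the mod $\ell$ cyclotomic character.

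\begin{theorem}\label{B}
Let $K\subset G(\A_f)$ be neat.
\begin{enumerate}
\item Let $\ell$ be any prime, and let $v\nmid\ell$ be a place with $K=K^v\GL_2(\cO_v)$. Then $T_v^2-(1+\mathbf Nv)^2S_v$ is nilpotent on $H^i(Sh_K(G),\F_\ell)$ for $i<g$.
\item Let $\ell>2$. If $H^i(Sh_K(G),\F_\ell)_\m\neq0$ for some $i<g$, then $\bar\rho_\m\simeq\psi\oplus\psi\epsilon^{-1}$ for a character $\psi$. If $\bar\rho_\m$ is absolutely irreducible, then $H^i_c(Sh_K(G),\F_\ell)_\m=H^i(Sh_K(G),\F_\ell)_\m$ vanishes for $i\neq g$.
\end{enumerate}
\end{theorem}

The next two results depend on the case $p=\ell$ of Theorem~\ref{A}, which goes beyond statements about Hecke eigenvalues. Put
\[
\tH^i(\Gamma,\Z_p):=\varprojlim_s\varinjlim_m H^i(\Gamma\cap\Gamma(p^m),\Z/p^s).
\]

\begin{theorem}\label{C}
Let $p$ be any prime, $\Gamma$ a congruence subgroup, and $i<g$. Then $\tH^i(\Gamma,\Z_p)$ is a finitely generated $\Z_p$-module on which $\SL_2(F\otimes\Q_p)$ acts trivially. Its rank is the coefficient of $t^i$ in
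\[
\left(\frac{1+t^2}{1-t^2}\right)^g.
\]
\end{theorem}

\noindent In particular the dual of completed cohomology has the largest possible codimension, namely $3g$, whenever it is non-zero in these degrees.

\begin{theorem}\label{D}
There is a constant $c$, depending only on $F$, with the following property. If $N\geq3$ is an integer with $\nu$ distinct prime factors, $i<g$, and $\ell$ is any prime, then
\[
\dim H_i(\Gamma(N),\F_\ell)\leq c\,\nu^{2i},\qquad
\log|H_i(\Gamma(N),\Z)_{\mathrm{tors}}|\leq c\,\nu^{2i}\log N.
\]
\end{theorem}

\begin{rem}
We do not determine the finite torsion subgroup of $\tH^i(\Gamma,\Z_p)$. We also do not treat the compact quaternionic Shimura varieties of \cite[\S7.5]{CT}.
\end{rem}

\subsection{The method of proof}

We prove Theorem~\ref{A}(2) first. Choose an auxiliary prime $q$ which splits completely in $F$, and a place $w\mid q$. The two degeneracy maps at $w$ form a diagram $Y_\bullet=(Y_0\leftarrow Y_{01}\to Y_1)$, whose cohomology is that of a $w$-arithmetic group. Each embedding $\tau:F\to\bar\Q$ gives a Hodge line bundle on $Y_\bullet$, with Chern class $\eta_\tau$. We prove two opposing statements about cup product with $\eta_\tau$.

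At $p$, its image is fixed by $\SL_2(F\otimes\Q_p)$ (Theorem~\ref{chern}). Indeed, $\eta_\tau$ is supported on one fibre of the $\tau$-component of the Hodge--Tate period morphism. A connected Lubin--Tate space parametrises deformations of this fibre, and these include its translates by $\SL_2(F_v)$, where $v\mid p$ is the place induced by $\tau$. Since $F$ is a field, every $v\mid p$ arises from a suitable embedding $\bar\Q\to\C_p$.

At $q$, for the embedding $\tau$ corresponding to $w$, the class $\eta_\tau$ behaves along the $w$-supersingular divisor like the hyperplane class of a $\PP^1$-bundle (Proposition~\ref{lefschetz}). So cup product with it is almost injective in the lowest degree where finiteness could fail.

Comparing the two statements, we deduce finiteness for a given coefficient system from finiteness for its twist by the Steinberg representation at $w$. After twisting at all $g$ places above $q$, the cohomology vanishes below degree $g$ (Proposition~\ref{vanish}).

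Several ingredients come from earlier work. The use of a split auxiliary prime and of Artin vanishing on Newton strata follows \cite{CT}, which builds on \cite{CS} and \cite{Boy}. The diagram $Y_\bullet$ goes back to Ihara \cite{Iha}. The deformation of the fibre uses the Igusa stacks of \cite{Zha,DHKZ,Kim}. Modifying a bundle at one embedding at a time is an idea from the plectic programme \cite{NS,LH}.

\subsection{Notation}

We fix $\bar\Q\subset\C$. We write $\Lambda:=\F_\ell$ and identify it with $\mu_\ell(\bar\Q)$. Cohomology of profinite groups is continuous cohomology. For a locally closed subvariety $Z$, the symbol $\Lambda_Z$ denotes the constant sheaf on $Z$ extended by zero.

Put $G^1:=\Res_{F/\Q}\SL_2$. The groups $\SL_2(F_v)$ and $G^1(\Q_p)$ are perfect and have no proper subgroups of finite index. Hence they act trivially on any finite set, and on any module having a finite filtration with trivial graded pieces.

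\section{Towers of Hilbert modular varieties}\label{sec:towers}

This section sets up the varieties and coefficient systems which appear in the induction, and states the result which the induction proves.

\subsection{The PEL tower}

Let $G^*\subset G$ be the subgroup of elements whose determinant lies in $\mathbb G_m$. It is the group of the PEL datum attached to $F^2$ with the form $\mathrm{Tr}_{F/\Q}(\lambda\det)$, for any totally positive $\lambda\in F$. For $K\subset G^*(\A_f)$ neat, let $X_K$ be the corresponding Shimura variety over $\bar\Q$, and let $Y_K$ be its neutral component. If $\mathfrak H$ is the upper half plane, then
\[
Y_K(\C)=(G^1(\Q)\cap K)\backslash\mathfrak H^g.
\]
By strong approximation, $G^1(\A_f)$ preserves the tower $(Y_K)_K$.

The tower $(X_K)_K$ carries a universal abelian scheme $A$ up to isogeny, with an action of $F$. Its sheaf of invariant differentials is a sum of $G^*(\A_f)$-equivariant line bundles $\omega_\tau$, indexed by the embeddings $\tau:F\to\bar\Q$.

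\subsection{Steinberg coefficients}

Fix primes $\ell$ and $p$, possibly equal, and an integer $N\geq3$ prime to $p$. Choose a prime $q\nmid2\ell pN$ which splits completely in $F$, and let $\Sigma$ be the set of places above $q$. Fix an embedding $\bar\Q\to\bar\Q_q$. For $u\in\Sigma$, let $\tau_u:F\to\bar\Q$ be the embedding which induces $u$.

A \emph{vertex} is a family $a=(a_u)_{u\in\Sigma}$, where $a_u$ is a vertex of the tree of $\SL_2(F_u)$. It determines a hyperspecial subgroup $K_{a,q}\subset G^*(\Q_q)$. For $m\geq0$, let $Y_a(m)\subset X_a(m)$ be the varieties with level $K_{a,q}$ at $q$ and principal level $Np^m$ away from $q$.

The group $K_{a,q}$ permutes the $q+1$ edges at $a_u$. Let $\St_u$ be the local system attached to the space of $\Lambda$-valued functions on these edges, modulo constants. For $T\subset\Sigma$ put $\St_T:=\bigotimes_{u\in T}\St_u$. In \S\S\ref{sec:towers}--\ref{sec:proof}, a tilde denotes the colimit over $m$; for example,
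\[
\tH^n(Y_a,\St_T):=\varinjlim_mH^n(Y_a(m),\St_T).
\]

\begin{thm}\label{technical}
For every vertex $a$, every $T\subset\Sigma$ and every $n<g$, the group $\tH^n(Y_a,\St_T)$ is finite.
\end{thm}

\subsection{The diagram attached to an edge}\label{diagram}

Let $T\subsetneq\Sigma$ and $w\in\Sigma\smallsetminus T$. Take two vertices $a_0,a_1$ which are adjacent at $w$ and equal elsewhere. Write $Y_e:=Y_{a_e}$ for $e=0,1$, and let $Y_{01}$ be the variety with level $K_{a_0,q}\cap K_{a_1,q}$ at $q$. For each $m$ we obtain a diagram of finite \'etale maps of degree $q+1$
\[
Y_\bullet=\bigl(Y_0\xleftarrow{\ \pi_0\ }Y_{01}\xrightarrow{\ \pi_1\ }Y_1\bigr).
\]
It is open and closed in the analogous diagram $X_\bullet$. On $Y_e$ we have $\St_w=\pi_{e*}\Lambda/\Lambda$.

A sheaf on such a diagram is a triple of \'etale sheaves with maps $\pi_e^*\mathcal F_e\to\mathcal F_{01}$. These triples form a topos, and there is an exact triangle
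\begin{equation}\label{MV}
R\Gamma(Y_\bullet,\mathcal F)\to R\Gamma(Y_0,\mathcal F_0)\oplus R\Gamma(Y_1,\mathcal F_1)\to R\Gamma(Y_{01},\mathcal F_{01})\xrightarrow{\ \partial\ }.
\end{equation}
The connecting map satisfies $\partial(b)\cup c=\pm\partial(b\cup c|_{Y_{01}})$. Direct and inverse images along maps of diagrams are computed termwise, so comparison and base change theorems apply to diagrams.

Since $w\notin T$, the sheaf $L:=\St_T$ is a local system on $X_\bullet$. Each $\omega_\tau$ is a line bundle on $X_\bullet$, and the Kummer sequence gives its Chern class
\[
\eta_\tau\in H^2(X_\bullet(0),\Lambda).
\]
We use the same symbol for its pullbacks. Note that if a line bundle on a diagram is obtained by gluing two trivial bundles by a unit $f$ on the middle term, then its Chern class is $\pm\partial\kappa$, where $\kappa$ is the Kummer class of $f$.

\begin{lem}\label{adm}
The smooth representation $\tH^n(Y_\bullet,L)$ of $G^1(\Q_p)$ is admissible. In particular, its subspace of invariants is finite.
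\end{lem}

\begin{proof}
Each of the three towers is a $G^1(\Z_p)$-cover of a space with the homotopy type of a finite complex. Its cohomology is therefore admissible \cite[Theorem 2.1.5]{Eme}; for $\ell\neq p$ this is immediate from the exactness of invariants under pro-$p$ groups. Admissibility is preserved by subquotients and extensions, so the lemma follows from \eqref{MV}.
\end{proof}

\section{Chern classes and the Hodge--Tate period morphism}

We keep the notation of \S\ref{diagram}. In this section we work at the prime $p$, and show that cup product with $\eta_\tau$ has small image.

\subsection{Statement and setup}

\begin{thm}\label{chern}
For every $\tau:F\to\bar\Q$ and every $n\geq0$, the image of
\[
\eta_\tau\cup-:\ \tH^n(Y_\bullet,L)\to\tH^{n+2}(Y_\bullet,L)
\]
is fixed by $G^1(\Q_p)$. Consequently this image is finite.
\end{thm}

The last assertion follows from the first by Lemma~\ref{adm}. Restriction from $X_\bullet$ to $Y_\bullet$ is surjective and equivariant, and $\eta_\tau$ is invariant. It therefore suffices to fix a place $v\mid p$ and prove that
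\begin{equation}\label{goal}
\eta_\tau\cup\gamma^*c=\eta_\tau\cup c\qquad\text{for all }c\in\tH^n(X_\bullet,L),\ \gamma\in\SL_2(F_v).
\end{equation}
This is a statement about varieties over $\bar\Q$. We may check it after base change along any embedding $\bar\Q\to C:=\C_p$. As $\mathrm{Gal}(\bar\Q/\Q)$ permutes the embeddings of $F$ transitively, we can choose one for which \emph{$\tau$ induces the place $v$}.

\subsubsection{}\label{comparison}
For the rest of this section all spaces are diamonds over $C$. Let $X^*_\bullet(m)$ be the diagram of minimal compactifications, and let
\[
j:\cX_\bullet:=\varprojlim_mX_\bullet(m)\hookrightarrow\cX^*_\bullet:=\varprojlim_mX^*_\bullet(m).
\]
The terms of $\cX^*_\bullet$ are spatial. We use the following facts, all of which allow $\ell=p$.
\begin{enumerate}
\item \'Etale cohomology of spatial diamonds turns cofiltered limits into colimits, and \'etale cohomology can be computed in the v-topology \cite[Propositions 14.7--14.9]{Sch}.
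\item Algebraic and analytic cohomology with constructible coefficients agree for varieties over $C$ \cite[Theorem 3.8.1]{Hub}. For proper varieties they also agree after base change to $\Spa(C',C'^+)$, where $C'/C$ is complete and algebraically closed \cite[Theorem 3.7.2]{Hub}.
\end{enumerate}
In particular, $H^n(\cX^*_\bullet,j_!L)=\tH^n_c(X_\bullet,L)$.

\subsubsection{}
The Hodge--Tate period morphism takes values in $\Fl=\prod_\sigma\PP^1$, the product being over the embeddings $\sigma:F\to C$. It records the subspace $\Lie A(1)\subset V_pA\otimes\cO$. It is equivariant for $G^*(\Q_p)$, which we let act on the left, and invariant under $G^*(\A_f^p)$. Let
\[
\pi:\cX_\bullet\to\PP^1
\]
be its $\tau$-component. After trivialising $\Z_p(1)$, we have $\pi^*\cO(1)\simeq\omega_\tau$, compatibly with the group actions \cite[Theorem 2.1.3]{CS}.

We identify $\Fl$ with a minuscule Schubert cell in the $B_{\mathrm{dR}}^+$-Grassmannian. Modifying the trivial bundle on the Fargues--Fontaine curve gives a map $\mathrm{BL}:\Fl\to\mathrm{Bun}_{G^*}$. The following is the case of our datum of \cite[Theorem D]{Kim}, which holds for all Shimura data of Hodge type and all $p$, and extends \cite{Zha,DHKZ}.

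\begin{thm}\label{igusa}
There is a v-stack $\mathrm{Igs}$ over $\mathrm{Bun}_{G^*}$, with an action of $G^*(\A_f^p)$ over $\mathrm{Bun}_{G^*}$, and an isomorphism
\[
\varprojlim_KX_K\simeq\mathrm{Igs}\times_{\mathrm{Bun}_{G^*}}\Fl.
\]
The projection to $\Fl$ is $\pi_\HT$. The Hecke action corresponds to the actions of $G^*(\A_f^p)$ on the first factor and of $G^*(\Q_p)$ on the second.
\end{thm}

\subsection{The support of the Chern class}

Let $\Omega:=\PP^1\smallsetminus\PP^1(F_v)$, where $F_v$ is embedded in $C$ by $\tau$.

\begin{lem}\label{cusps}
The closure of the image of $\pi^{-1}(\Omega)$ in $X^*_\bullet(m)$ contains no cusp.
\end{lem}

\begin{proof}
Let $U$ be this image in one of the three terms; it is open. Let $X^\circ$ be the good reduction locus, which is a quasi-compact open subset of the complement of the cusps. Its closure consists of specialisations of its points, so it contains no cusp. We show that $U\subset X^\circ$.

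If not, there is an affinoid $U'\subset U$ for which the constructible set $U'\smallsetminus X^\circ$ is non-empty. It then contains a classical point \cite[\S4]{Hub93}. The corresponding abelian variety $A/C$ has semistable reduction with non-zero toric part. The rational character group of the toric part is an $F$-vector space, so the reduction is purely toric. Thus $A$ is the quotient of a torus $\mathbf T$ by a lattice, and its Hodge--Tate filtration is $V_p\mathbf T\otimes C$. The value of $\pi$ at any point above $A$ then lies in $\PP^1(F_v)$, a contradiction.
\end{proof}

Fix $x\in\Omega(C)$ and put $Z_\bullet:=\pi^{-1}(x)$. By Lemma~\ref{cusps}, the inclusion $\iota:Z_\bullet\to\cX^*_\bullet$ has closed image, and this image is generalising. Pulling back the cycle class of $x$ gives
\[
\theta\in H^2_{Z_\bullet}(\cX_\bullet,\Lambda)=H^2_{Z_\bullet}(\cX^*_\bullet,\Lambda).
\]
Let $\eta_c\in\tH^2_c(X_\bullet,\Lambda)$ be the image of $\theta$.

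\begin{lem}\label{support}
The image of $\eta_c$ in $\tH^2(X_\bullet,\Lambda)$ is $\eta_\tau$.
\end{lem}

\begin{proof}
The two classes clearly agree on $\cX_\bullet$. As this space is not quasi-compact, we must descend to a finite level.

A line bundle with a chosen $\ell$-th root on an open subset has a refined Chern class, supported on the complement. Let $s$ be a linear form of norm one vanishing at $x$. It trivialises $\cO(1)$ away from $x$, and the refined class of the resulting root is the cycle class of $x$. Choose $r$ so large that the affinoid
\[
V:=\{[y_1:y_2]\ :\ |s(y)|\geq|p|^r\max(|y_1|,|y_2|)\}
\]
contains $\PP^1(F_v)$, and put $m:=r+3$. If $k\in G^*(\Z_p)$ is congruent to $1$ modulo $p^m$, then $k$ preserves $V$ and $k^*s/s\in1+p^3\cO^+(V)$. The continuous cocycle
\[
k\mapsto\exp\bigl(\ell^{-1}\log(k^*s/s)\bigr)
\]
makes our root on $V$ equivariant for the group of such $k$. Its pullback therefore descends to an $\ell$-th root of $\omega_\tau$, in the v-topology, on the image of $\pi^{-1}(V)$ in $X_\bullet(m)$.

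By Lemma~\ref{cusps}, the complement of this image in $X_\bullet(m)$ is closed in $X^*_\bullet(m)$. So the refined class gives an element of $H^2_c(X_\bullet(m),\Lambda)$. By construction, it maps to $\eta_\tau$ in $H^2(X_\bullet(m),\Lambda)$ and pulls back to $\eta_c$.
\end{proof}

\subsection{Deforming a fibre of the period morphism}

\subsubsection{}
Let $S$ be affinoid perfectoid over $C$. The relative Fargues--Fontaine curve for $\Q_p$ has a divisor $\infty\simeq S$. Its preimage in the curve for $F_v$ is a \emph{disjoint} union of divisors $\infty_\sigma$, indexed by the embeddings $\sigma$ which induce $v$.

For $y\in\PP^1(S)$, let $\cE_y$ be the minuscule modification of $\cO^2$ on the latter curve which is given by $y$ at $\infty_\tau$ and is trivial elsewhere. We use the same convention as for $\mathrm{BL}$. The determinant of $\cE_y$, viewed as a sheaf of meromorphic functions, does not depend on $y$. At a geometric point, $\cE_y$ is either $\cO\oplus\cO(\pm1)$ or $\cO(\pm\frac12)$, and the first case occurs exactly when $y$ is $F_v$-rational. Define
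\[
P(S):=\{(y,\alpha)\ :\ y\in\Omega(S),\ \alpha:\cE_x\xrightarrow{\sim}\cE_y,\ \det\alpha=1\}.
\]
By \cite[Theorem III.4.5]{FS}, the isomorphisms $\cE_x\simeq\cE_y$ form a pro-\'etale torsor over $\Omega$ under the unit group of the quaternion division algebra over $F_v$. The reduced norm is surjective. Hence $P\to\Omega$ is a torsor under the compact $p$-adic Lie group $J$ of quaternions of norm one.

The group $\SL_2(F_v)$ acts on $P$ by $\gamma(y,\alpha)=(\gamma y,\gamma\alpha)$, and this action commutes with $J$. Put $t_\gamma:=(\gamma x,\gamma)\in P(C)$. The next lemma is a weak form of Strauch's theorem on the components of the Lubin--Tate tower \cite{Str}; we include a proof.

\begin{lem}\label{connected}
Every locally constant function on $|P|$ takes the same value at $t_1$ and at $t_\gamma$.
\end{lem}

\begin{proof}
Write $\Omega$ as an increasing union of connected open affinoids $\Omega_r$ containing $x$ and $\gamma x$, and let $P_r$ be the preimage of $\Omega_r$. We have $\pi_0(P_r)=\varprojlim_H\pi_0(P_r/H)$, where $H$ runs over the open normal subgroups of $J$. The group $J$ acts transitively on this set. Let $J_r$ be the stabiliser of the component of $t_1$.

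The $J_r$ form an increasing sequence of closed subgroups. It is eventually constant: the closure of its union is a compact $p$-adic Lie group, and so has an open pro-$p$ subgroup with open Frattini subgroup. Thus, for one large $r$ and all $H$, we have $\pi_0(P_r/H)=\pi_0(P/H)$. This set is finite, so $\SL_2(F_v)$ acts trivially on it. Hence $t_1$ and $t_\gamma$ lie in the same connected component of $P_r$.
\end{proof}

\begin{prop}\label{family}
There are a morphism $h:Z_\bullet\times P\to\cX_\bullet$ and an isomorphism $h^*L\simeq\mathrm{pr}_1^*L$ with the following property. For each $\gamma\in\SL_2(F_v)$, their restrictions to $Z_\bullet\times\{t_\gamma\}$ are the action of $\gamma$ and the natural isomorphism $\gamma^*L\simeq L$.
\end{prop}

\begin{proof}
We first work at infinite level at all primes. Let $z$ be an $S$-point with $\pi_\HT(z)=(x_\sigma)$ and $x_\tau=x$, and let $(y,\alpha)\in P(S)$.

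We regard $\alpha$ as a meromorphic automorphism of the trivial $G^1$-bundle on the curve for $\Q_p$, equal to the identity at the places above $p$ other than $v$. It is regular away from $\infty_\tau$. So for $\sigma\neq\tau$ it has a value $\alpha_\sigma\in\SL_2(\cO(S))$ at $\infty_\sigma$, with $\alpha_\sigma=1$ if $\sigma$ does not induce $v$. Set
\[
y_\tau:=y,\qquad y_\sigma:=\alpha_\sigma x_\sigma\quad(\sigma\neq\tau).
\]
Then $\alpha$ carries the point $(x_\sigma)$ of the $B_{\mathrm{dR}}^+$-Grassmannian to $(y_\sigma)$, as one checks on the lattices, one embedding at a time. It therefore defines an isomorphism of $G^*$-bundles $\mathrm{BL}((x_\sigma))\simeq\mathrm{BL}((y_\sigma))$.

By Theorem~\ref{igusa}, the point $z$ is a triple $(b,(x_\sigma),\beta)$, where $b$ is a point of $\mathrm{Igs}$ and $\beta$ is an isomorphism from the bundle attached to $b$ to $\mathrm{BL}((x_\sigma))$. Define
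\[
h(z,(y,\alpha)):=(b,(y_\sigma),\alpha\circ\beta).
\]
This is functorial in $S$, and $h(z,t_\gamma)=\gamma z$. It commutes with $G^*(\A_f^p)$, which acts only through $\mathrm{Igs}$. Hence $h$ descends compatibly to the three levels in the diagram. As $L$ is attached to a representation of the level at $q$, the same equivariance gives the isomorphism of local systems.
\end{proof}

\subsection{Proof of Theorem~\ref{chern}}

When $\ell=p$, cohomology classes on analytic spaces can vary in connected families. We avoid this by pushing forward to $\cX^*_\bullet$, where they cannot.

\begin{lem}\label{rigid}
For $\xi\in H^k(\cX^*_\bullet\times P,j_!L)$, the restrictions of $\xi$ at $t_1$ and at $t_\gamma$ are equal in $\tH^k_c(X_\bullet,L)$.
\end{lem}

\begin{proof}
Consider the $k$-th direct image of $j_!L$ along the projection to $P$. By \S\ref{comparison}(1), its stalk at a geometric point $\Spa(C',C'^+)$ is
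\[
\varinjlim_mH^k\bigl(X^*_\bullet(m)\times\Spa(C',C'^+),j_!L\bigr).
\]
By \S\ref{comparison}(2) and proper base change for schemes, the natural map from $\tH^k_c(X_\bullet,L)$ to this group is an isomorphism. So the direct image is a constant sheaf, and $\xi$ defines a locally constant function on $|P|$. Now apply Lemma~\ref{connected}.
\end{proof}

Since $Z_\bullet$ is closed and generalising, $R\iota_*$ is extension by zero, and the same holds after taking the product with $P$. This is checked on stalks using \S\ref{comparison}(1), as in \cite[\S7.3]{CT}. We may thus view $\theta$ as a morphism $\iota_*\Lambda\to\Lambda[2]$. Tensoring it with $j_!L$ and pulling back to $\cX^*_\bullet\times P$ gives a map
\[
\theta_*:H^n(Z_\bullet\times P,L)\to H^{n+2}(\cX^*_\bullet\times P,j_!L),
\]
which is compatible with restriction to points of $P$.

Let $c\in\tH^n(X_\bullet,L)$ and put $\xi:=\theta_*(h^*c)$. By Proposition~\ref{family}, the restriction of $\xi$ at $t_\gamma$ is $\eta_c\cup\gamma^*c$. Lemma~\ref{rigid} gives $\eta_c\cup\gamma^*c=\eta_c\cup c$ in $\tH^{n+2}_c(X_\bullet,L)$. Forgetting supports and using Lemma~\ref{support}, we obtain \eqref{goal}. \qed

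\section{Nearby cycles at the auxiliary prime}

We now work at $q$. We compute the nearby cycles of $\St_T$, and deduce a vanishing theorem and a Lefschetz property for $\eta_{\tau_w}$. All constructions are made at level $m=0$ and pulled back to level $m$ along finite \'etale maps, so we omit $m$.

\subsection{Integral models}\label{models}

Fix a vertex and write $Y$ for the corresponding variety. The moduli interpretation gives a smooth model $\cY$ over $W:=W(\bar\F_q)$, with special fibre $\bar Y$. For $u\in\Sigma$, the $q$-divisible group $A[u^\infty]$ has height two and dimension one. Let $D_u\subset\bar Y$ be the reduced locus where it is supersingular. For $U\subset\Sigma$ put $D_U:=\bigcap_{u\in U}D_u$, with $D_\emptyset=\bar Y$.

For $T\subset\Sigma$, let $\cY^T\to\cY$ classify families of subgroup schemes $H_u\subset A[u]$ of order $q$, for $u\in T$. It is the fibre product of the maps $\varpi_u:\cY^{\{u\}}\to\cY$. Let $f_u$ be the function by which the isogeny $A\to A/H_u$ acts on $\omega_{\tau_u}$, with respect to local bases.

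We recall the following facts from \cite{Pap,GO,GK}. Since $q$ is totally split, Serre--Tate theory reduces the local assertions to the case of modular curves.
\begin{enumerate}
\item The $D_u$ are smooth and proper, and their union is a strict normal crossings divisor.
\item The map $\varpi_u$ is finite flat. The special fibre of $\cY^{\{u\}}$ is the union of two smooth closed subschemes. One maps isomorphically to $\bar Y$, and the other maps to $\bar Y$ by a universal homeomorphism. They meet transversally along the reduced preimage of $D_u$, which maps isomorphically to $D_u$.
\item Let $z$ be a closed point of the special fibre of $\cY^T$, and let $U$ be the set of $u\in T$ for which $z$ lies above $D_u$. \'Etale locally at $z$, the functions $f_u$ extend to a smooth morphism from $\cY^T$ to the product over $u\in U$ of the curves $\operatorname{Spec}W[f_u,f'_u]/(f_uf'_u-q)$.
\end{enumerate}
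We also need two global facts.
\begin{enumerate}\setcounter{enumi}{3}
\item For $U\neq\emptyset$, the Newton stratum $D_U\smallsetminus\bigcup_{u\notin U}D_u$ is affine. So is the complement of $\bigcup_uD_u$ in the minimal compactification of $\bar Y$. See \cite[Proposition 6.3.1]{GoKo}, and compare \cite[Lemma 7.2.4]{CT}.
\item The mod $\ell$ cohomology of the geometric generic fibre of $\cY^T$ equals the cohomology of $R\Psi\Lambda$ on its special fibre \cite[Corollary 5.20]{LS}.
\end{enumerate}

\subsection{Steinberg coefficients}

Put $\cS_u:=R\Psi(\St_u)$, a complex on $\bar Y$.

\begin{lem}\label{nearby}\leavevmode
\begin{enumerate}
\item We have $\cH^0(\cS_u)\simeq\Lambda_{\bar Y\smallsetminus D_u}$ and $\cH^1(\cS_u)\simeq\Lambda_{D_u}$, and the other cohomology sheaves vanish. The sheaf $\cH^1(\cS_u)$ is generated by the Kummer class $\kappa_u$ of $f_u$.
\item For each $u$, let $L_u$ be one of $\Lambda$, $\varpi_{u*}\Lambda$ or $\St_u$. Then the product map $\bigotimes_uR\Psi L_u\to R\Psi(\bigotimes_uL_u)$ is an isomorphism, and this complex computes $H^*(Y,\bigotimes_uL_u)$.
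\end{enumerate}
\end{lem}

\begin{proof}
For the curve $ff'=q$, the stalk of $R^*\Psi\Lambda$ at the node has a basis consisting of $1$ and the Kummer class of $f$. Fact (3) and the K\"unneth formula for nearby cycles \cite[Th\'eor\`eme 4.7]{Ill} show that the stalk of $R^*\Psi\Lambda$ at $z\in\cY^T$ is the exterior algebra on the classes $\kappa_u$, $u\in U$. These classes do not depend on the local bases, since units in a strictly henselian local ring of $\cY^T$ are $\ell$-th powers.

Nearby cycles commute with finite direct images. By fact (2), on the special fibre we have $\varpi_{u*}\Lambda=\ker(\Lambda\oplus\Lambda\to\Lambda_{D_u})$. Its quotient by the diagonal is $\Lambda_{\bar Y\smallsetminus D_u}$. This gives the first assertion.

If no $L_u$ equals $\St_u$, the second assertion follows from the description of the stalks and from fact (5). The general case follows by induction on the number of Steinberg factors, using $0\to\Lambda\to\varpi_{u*}\Lambda\to\St_u\to0$.
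\end{proof}

It follows that
\begin{equation}\label{sheaves}
R^k\Psi(\St_T)\simeq\bigoplus_{U\subset T,\ |U|=k}\Lambda_{D_U\smallsetminus\bigcup_{u\in T\smallsetminus U}D_u}.
\end{equation}
In particular, each stalk of $R\Psi(\St_T)$ is one-dimensional and lies in a single degree.

\begin{prop}\label{vanish}
We have $H^n(Y,\St_\Sigma)=0$ for $n<g$.
\end{prop}

\begin{proof}
For $T=\Sigma$, the subvarieties in \eqref{sheaves} are the Newton strata. The stratum $Z_U$ indexed by $U$ is smooth of dimension $g-|U|$. It suffices to show that $H^b(\bar Y,\Lambda_{Z_U})=0$ for $b<g-|U|$.

If $U\neq\emptyset$, then $D_U$ is proper, so this group is $H^b_c(Z_U,\Lambda)$. It vanishes in the stated range by fact (4), Artin vanishing and Poincar\'e duality.

If $U=\emptyset$, let $\jmath:Z_\emptyset\to Z^*$ be the inclusion into the affine variety obtained by adding the cusps. The divisors $D_u$ do not meet the cusps, so $H^b(\bar Y,\Lambda_{Z_\emptyset})=H^b_c(Z^*,R\jmath_*\Lambda)$. This is dual to $H^{2g-b}(Z^*,\jmath_!\Lambda)$, which is zero for $b<g$ by Artin vanishing.
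\end{proof}

\subsection{The Lefschetz property along the supersingular divisor}\label{ss}

Return to the diagram $Y_\bullet$ and the local system $L=\St_T$, with $w\notin T$. Put $\eta:=\eta_{\tau_w}$. The map $(A,H_w)\mapsto(A/H_w,A[w]/H_w)$ identifies $\cY_0^{\{w\}}$ with $\cY_1^{\{w\}}$, so we have an integral model of the whole diagram. By fact (2), the maps $\pi_0$ and $\pi_1$ identify the reduced $w$-supersingular loci in its three terms. Call this common variety $D$.

For $e\in\{0,1,01\}$, let $\cK_e$ be the restriction to $D$ of the nearby cycles of $L$ on $Y_e$. The derived direct image of $R\Psi L|_D$ from the constant diagram $(D\leftarrow D\to D)$ to $D$ is
\[
\cM:=\operatorname{fib}(\cK_0\oplus\cK_1\to\cK_{01}).
\]
Applying the same functor to $\eta:L\to L[2]$ gives $\eta:\cM\to\cM[2]$. The restriction map $H^*(Y_\bullet,L)\to H^*(D,\cM)$ commutes with $\eta$.

\begin{prop}\label{lefschetz}
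The projection $\cM\to\cK_0$ has a section $s$, and
\[
(s,\eta\circ s):\cK_0\oplus\cK_0[-2]\to\cM
\]
is an isomorphism.
\end{prop}

\begin{proof}
By Lemma~\ref{nearby}, the cone of $\cK_1\to\cK_{01}$ is $\cK_1\otimes\cS_w|_D\simeq\cK_1[-1]$. So there is an exact triangle
\[
\cM\to\cK_0\to\cK_1[-1]\to.
\]
By \eqref{sheaves}, for $e=0,1$ the sheaf $\cH^k(\cK_e)$ is a sum of sheaves $\Lambda_Z$, where $Z$ is smooth of dimension $g-1-k$ and $Z\to D$ is an affine immersion. Each $\Lambda_Z[g-1-k]$ is perverse \cite[Corollaire 4.1.3]{BBD}. Hence $\cK_0[g-1]$ and $\cK_1[g-1]$ are perverse, and $\operatorname{Hom}(\cK_0,\cK_1[-1])=0$. This gives the section $s$.

We check the second assertion on the stalk at a closed point $z\in D$. The complex $\cK_{0,z}$ is one-dimensional, in some degree $k$. Apply Lemma~\ref{nearby}(2) to $L\otimes\pi_{e*}\Lambda$ for $e=0,1$. It shows that
\[
H^*(\cK_{01,z})=I\oplus\kappa_wI,
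\]
where $I$ is a line in degree $k$ onto which both $H^*(\cK_{0,z})$ and $H^*(\cK_{1,z})$ map isomorphically. By \eqref{MV}, the non-zero cohomology groups of $\cM_z$ are
\[
H^k(\cM_z)\xrightarrow{\sim}I,\qquad H^{k+2}(\cM_z)=\partial(\kappa_wI)\simeq I.
\]

The stalk $\cM_z$ is the cohomology of the diagram of Milnor fibres at $z$. On this diagram, $\omega_{\tau_w}$ is obtained by gluing two trivial bundles by the unit $f_w$. Therefore $\eta$ restricts to $\pm\partial\kappa_w$. For $c\in H^k(\cM_z)$ we get $\eta\cup c=\pm\partial(\kappa_w\cup c)$. So $\eta:H^k(\cM_z)\to H^{k+2}(\cM_z)$ is an isomorphism, as required.
\end{proof}

\section{The structure of the cohomology below the middle degree}\label{sec:proof}

Here we combine the results at $p$ and at $q$.

\subsection{Proof of Theorem~\ref{technical}}

We use induction on $n$ and, for fixed $n$, descending induction on $|T|$, treating all vertices at once. The case $T=\Sigma$ is Proposition~\ref{vanish}. Otherwise choose $w\notin T$, form the diagram $Y_\bullet$ with $a_0=a$, and put $L=\St_T$. The induction hypothesis says that
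\begin{enumerate}
\item[(a)] $\tH^k(Y_0,L)$ is finite for $k<n$;
\item[(b)] $\tH^k(Y_e,L\otimes\St_w)$ is finite for $k\leq n$ and $e=0,1$.
\end{enumerate}
With the notation of \S\ref{ss}, put
\[
B^k:=\tH^k(D,\cK_0),\qquad E^k:=\tH^k(\bar Y_0,R\Psi L\otimes\Lambda_{\bar Y_0\smallsetminus D}),
\]
and consider the restriction maps
\[
\tH^n(Y_\bullet,L)\xrightarrow{\ \alpha\ }\tH^n(Y_0,L)\xrightarrow{\ \beta\ }B^n.
\]

\subsubsection{Step 1: $\beta$ has finite kernel, and $B^k$ is finite for $k<n$}
Excision for $R\Psi L$ gives exact sequences
\[
E^k\to\tH^k(Y_0,L)\to B^k\to E^{k+1}.
\]
Tensoring the truncation triangle of $\cS_w$ with $R\Psi L$ and using Lemma~\ref{nearby}, we also get exact sequences
\[
B^{k-2}\to E^k\to\tH^k(Y_0,L\otimes\St_w).
\]
Let $k\leq n$ and suppose that $B^{k-2}$ is finite. The second sequence and (b) show that $E^k$ is finite. The first sequence and (a) then show that $B^{k-1}$ is finite. Since $B^{-2}=0$, induction on $k$ gives the finiteness of $E^n$ and of $B^k$ for $k<n$. The kernel of $\beta$ is a quotient of $E^n$.

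\subsubsection{Step 2: $\alpha$ has finite cokernel}
The cone of $R\Gamma(Y_1,L)\to R\Gamma(Y_{01},L)$ is $R\Gamma(Y_1,L\otimes\St_w)$. By \eqref{MV}, the cokernel of $\alpha$ embeds in $\tH^n(Y_1,L\otimes\St_w)$, which is finite by (b).

\subsubsection{Step 3: $\beta\alpha$ has finite image}
The map $\beta\alpha$ factors through $\tH^n(D,\cM)$. By Proposition~\ref{lefschetz},
\[
\tH^n(D,\cM)=sB^n\oplus\eta sB^{n-2},
\]
and $\eta$ is injective on $sB^n$. As $B^{n-2}$ is finite, the kernel of $\eta$ on $\tH^n(D,\cM)$ is finite. On the other hand, by Theorem~\ref{chern}, the kernel of $\eta$ on $\tH^n(Y_\bullet,L)$ has finite index. The latter kernel maps into the former. Hence $\tH^n(Y_\bullet,L)$ has finite image in $\tH^n(D,\cM)$.

\medskip
By Steps 1 and 3, the image of $\alpha$ is finite. By Step 2, so is $\tH^n(Y_0,L)$. \qed

\subsection{Proof of Theorem~\ref{A}}

\subsubsection{Finiteness}
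Take $T=\emptyset$ and the standard vertex in Theorem~\ref{technical}. We find that $\varinjlim_mH^i(\Gamma(Np^m),\F_\ell)$ is finite for $i<g$ and all $N\geq3$ prime to $p$. Given $\Gamma$, choose $N$ and $r$ with $\Gamma(Np^r)\subset\Gamma$. For $m\geq r$, the finite group $(\Gamma\cap\Gamma(p^m))/\Gamma(Np^m)$ does not depend on $m$. Its Hochschild--Serre spectral sequence gives assertion (2).

\subsubsection{Triviality of the action}
The group $G^1(\Q_p)$ acts trivially on the finite groups just considered. Taking the colimit over $N$, it acts trivially on
\[
\mathbf H^i:=\varinjlim_MH^i(\Gamma(M),\F_\ell),
\]
where $M$ runs over all positive integers. This holds for every $p$, and each class is fixed by an open subgroup. So $G^1(\A_f)$ acts trivially on $\mathbf H^i$.

Now $\Pi^i:=\varinjlim_KH^i(Sh_K(G),\F_\ell)$ is the space of sections of a sheaf on the profinite set $\varprojlim_K\pi_0(Sh_K(G))$. Its stalk at a point is the colimit of the cohomology of the corresponding components. The group $G(\A_f)$ acts transitively on this set, and its normal subgroup $G^1(\A_f)$ fixes every point. So it suffices to treat the stalk at the neutral point.

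By Chevalley's theorem on units, given $M$, there is a $K$ such that the determinant of each element of $G(\Q)\cap K$ is the square of a unit congruent to $1$ modulo $M$. Hence the neutral components and the varieties $\Gamma(M)\backslash\mathfrak H^g$ form mutually cofinal towers. The stalk is therefore $\mathbf H^i$, and (1) follows.

\subsubsection{Sharpness}
The dimension of $H^g(\Gamma\cap\Gamma(p^m),\F_\ell)$ is unbounded in $m$, because that of the space of cusp forms of parallel weight two is. The principal congruence subgroups of $G^1(\Z_p)$ have mod $\ell$ cohomology of bounded dimension in each degree. If (2) held for $i=g$, the Hochschild--Serre spectral sequence would give a contradiction.

Finally, suppose that (1) held for $i=g$. The Hochschild--Serre spectral sequence for the level away from $p$ would show that $G^1(\Q_p)$ acts trivially on $\varinjlim_mH^g(\Gamma(Np^m),\F_\ell)$. Being admissible, this group would be finite, which we have just excluded. \qed

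\section{Applications}

In this section we deduce Theorems~\ref{B}, \ref{C} and~\ref{D}.

\subsection{Hecke eigenvalues: proof of Theorem~\ref{B}}

Let $\bar K$ be the quotient of $K$ by the closure of $F^\times\cap K$. Let $t:=\operatorname{diag}(\varpi,1)\in\GL_2(F_v)$, where $\varpi$ is a uniformiser. There is a spectral sequence
\[
H^a(\bar K,\Pi^b)\Rightarrow H^{a+b}(Sh_K(G),\F_\ell),
\]
on which $T_v$ acts as $\mathrm{cor}\circ t_*\circ\mathrm{res}$. The corestriction is from $\bar K':=\bar K\cap t\bar Kt^{-1}$, which has index $1+\mathbf Nv$.

For $b<g$, the action of $G(\A_f)$ on $\Pi^b$ factors through the determinant. So the action of $t$ on the coefficients induces an automorphism $\delta$ of $H^a(\bar K,\Pi^b)$, and $S_v=\delta^2$. Consider the subgroup of $\bar K'$ generated by $K^v$ and the diagonal matrices in $\GL_2(\cO_v)$. It is centralised by $t$, so $t_*\circ\mathrm{res}$ and $\mathrm{res}\circ\delta$ agree after restriction to it. Its profinite index in $\bar K'$ is prime to $\ell$, so this restriction is injective. Therefore $T_v=(1+\mathbf Nv)\delta$, and (1) follows.

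For (2), we use \cite[Theorem 2.2.1]{CT}: for almost all $v$, the characteristic polynomial of a geometric Frobenius element under $\bar\rho_\m$ is $X^2-T_vX+\mathbf Nv\,S_v$ modulo $\m$. Suppose that $\m$ occurs in a degree below $g$. By (1) and the Chebotarev density theorem, the eigenvalues of $\bar\rho_\m(\gamma)$ have ratio $\epsilon(\gamma)^{\pm1}$ for all $\gamma$.

The projective image of $\ker\epsilon$ is then an $\ell$-group, so $\ker\epsilon$ preserves a line. Being normal, it acts semisimply, and hence by scalars. Thus $\bar\rho_\m$ has cyclic projective image and is a sum of characters $\psi_1\oplus\psi_2$. A group is not the union of two proper subgroups, so $\psi_1/\psi_2$ is $\epsilon$ or $\epsilon^{-1}$.

If $\bar\rho_\m$ is absolutely irreducible, then neither $\m$ nor its dual ideal occurs below degree $g$. For both ideals, cohomology agrees with compactly supported cohomology after localisation \cite[Lemma 2.3.1]{CT}. Poincar\'e duality finishes the proof. \qed

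\subsection{Completed cohomology: proof of Theorem~\ref{C}}

By Theorem~\ref{A} and d\'evissage, $\varinjlim_mH^i(\Gamma\cap\Gamma(p^m),\Z/p^s)$ is finite for $i<g$. So $\tH^i(\Gamma,\Z_p)$ is a pro-$p$ group with trivial action of $G^1(\Q_p)$, and its quotient by $p$ embeds in the finite group for $s=1$. It is therefore finitely generated.

\subsubsection{}
Put $V^b:=\tH^b(\Gamma,\Z_p)[1/p]$. Replacing $\Gamma$ by $\Gamma\cap\Gamma(p^m)$, we may assume that it is neat. Let $K_p$ be its closure in $G^1(\Z_p)$. The Hochschild--Serre spectral sequences with $\Z/p^s$-coefficients have finite terms, by admissibility. Their limit, with $p$ inverted, is a multiplicative spectral sequence converging to $H^*(\Gamma,\Q_p)$, with
\[
E_2^{a,b}=H^a(K_p,\Q_p)\otimes V^b\qquad(b<g).
\]
By Lazard \cite{Laz}, $H^*(K_p,\Q_p)$ is the cohomology of the Lie algebra of $K_p$. It is thus an exterior algebra on classes $y_1,\dots,y_g$ of degree three. In degrees below $g$, the algebra $H^*(\Gamma,\Q_p)$ agrees with $R:=\Q_p[\eta_\tau]_\tau/(\eta_\tau^2)$, by \cite[Chapter III]{Fre}. In particular $V^1=0$. This settles the case $g=2$, so assume $g\geq3$.

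The classes $y_k$ map to zero in $H^3(\Gamma,\Q_p)$. For $g>3$ this group vanishes. For $g=3$, we may pass to a principal congruence subgroup. The $y_k$ extend to $G^*(\Z_p)$, which is the group of a cover defined over a number field. Their images are therefore Galois invariant. But $H^3$ of a smooth variety has weights at least three \cite{Del}, so they vanish.

Since $V^1=0$, it follows that $y_k=d_3\xi_k$ for some $\xi_k\in V^2$. The next proposition completes the proof.

\begin{prop}
The map $R[\xi_1,\dots,\xi_g]\to V^*$ is bijective in degrees below $g$.
\end{prop}

\begin{proof}
Let $\mathcal A:=\bigwedge(y_1,\dots,y_g)\otimes R[\xi_1,\dots,\xi_g]$, with the $R$-linear derivation given by $d\xi_k=y_k$. This is a polynomial de Rham complex in characteristic zero, so its cohomology is $R$.

Let $2\leq b<g$ and assume the result in degrees below $b$. The rows of $E_2$ below row $b$ agree with those of $\mathcal A$. As $H^2(K_p,\Q_p)=0$, multiplicativity shows that $d_2$ vanishes on rows up to $b$. On rows below $b$ we have $d_3=d$. Hence $E_4^{a,b'}=0$ whenever $a>0$ and $b'\leq b-3$.

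It follows that $E_\infty^{a,b-a}=0$ for $a>0$, and that $d_r$ vanishes on $E_r^{0,b}$ for $r\geq4$. We obtain an exact sequence
\[
0\to H^b(\Gamma,\Q_p)\to V^b\xrightarrow{d_3}\ker\bigl(d|\mathcal A^{3,b-2}\bigr).
\]
It receives a map from the exact sequence
\[
0\to R^b\to\mathcal A^{0,b}\to\ker\bigl(d|\mathcal A^{3,b-2}\bigr)\to0,
\]
which is bijective on the outer terms. So it is bijective on the middle term.
\end{proof}

\subsection{Growth of homology: proof of Theorem~\ref{D}}

Below, $c$ denotes a positive integer depending only on $F$, which may change from line to line. Put $K_1:=\prod_{p\mid N}G^1(\Z_p)$ and $Q:=\SL_2(\cO_F/N)$, and let $K_N:=\ker(K_1\to Q)$. Set
\[
M^b_s:=\varinjlim_mH^b(\Gamma(N^m),\Z/\ell^s).
\]
For $b<g$, the group $\prod_{p\mid N}G^1(\Q_p)$ acts trivially on $M^b_s$. This follows from Theorem~\ref{A}, by the Hochschild--Serre spectral sequence for the level away from $N$ and d\'evissage in $s$. We use the spectral sequences
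\begin{align}
H^a(K_1,M^b_s)&\Rightarrow H^{a+b}(\SL_2(\cO_F),\Z/\ell^s),\label{ss1}\\
H^a(K_N,M^b_s)&\Rightarrow H^{a+b}(\Gamma(N),\Z/\ell^s).\label{ss2}
\end{align}

\subsubsection{Betti numbers}
Consider a Sylow $\ell$-subgroup of the factor of $K_1$ or $K_N$ at $p$. If $p\neq\ell$, it is a product of at most $g$ cyclic or generalised quaternion groups. If $p=\ell$, it is an extension of an $\ell$-group of bounded composition length by a uniform group of dimension $3g$, and the mod $\ell$ cohomology of the latter has dimension $2^{3g}$ \cite{Laz}. In both cases the cohomology in degrees at most $g$ has dimension at most $c$. By the K\"unneth formula, $H^a(K_1,\F_\ell)$ and $H^a(K_N,\F_\ell)$ have dimension at most $c\nu^a$ for $a\leq g$.

The integral homology of $\SL_2(\cO_F)$ is finitely generated in each degree. So for $b<g$, the spectral sequence \eqref{ss1} gives
\[
\dim M_1^b\leq c+\sum_{a=2}^{b+1}c\nu^a\dim M_1^{b+1-a}.
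\]
By induction, $\dim M_1^b\leq c\nu^{2b}$. The first bound of the theorem now follows from \eqref{ss2}.

\subsubsection{Torsion}
By the first bound, $H_i(\Gamma(N),\Z)$ is generated by at most $c\nu^{2i}$ elements. It remains to show that its torsion subgroup has exponent at most $N^c$.

Let $\ell^m$ be the exact power of $\ell$ dividing $N$. If $m=0$, then $H^a(K_N,\Z_\ell)=0$ for $a>0$. If $m>0$ and $\ell^m\neq2,4$, the integral Lazard isomorphism \cite[Theorem 3.1.1 and \S3.3]{HKN} identifies $H^*(K_N,\Z_\ell)$ with the cohomology of the Lie algebra $\ell^m\mathfrak{sl}_2(\cO_F)\otimes\Z_\ell$. Its Chevalley--Eilenberg complex is that of $\mathfrak{sl}_2(\cO_F)\otimes\Z_\ell$, with the differential multiplied by $\ell^m$. The two excluded cases contribute a constant. Hence an integer $e=cN$ kills the torsion in $H^a(K_N,\Z_\ell)$ for all $\ell$ and all $a\leq g$.

Let $t:=\sum_{\gamma\in Q}(1-\gamma)\in\Z[Q]$. By Lazard's theorem, $Q$ acts trivially on $H^a(K_N,\Q_\ell)$. So $et$ kills $H^a(K_N,\Z_\ell)$ for $a\leq g$. By the universal coefficient theorem, $(et)^2$ kills $H^a(K_N,M^b_s)$ for $a,b<g$. By \eqref{ss2}, $(et)^{2g}$ kills $H^i(\Gamma(N),\Z/\ell^s)$ for all $\ell$ and $s$. It therefore kills $H_i(\Gamma(N),\Z)$.

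Let $z$ be a torsion class in this group. Then $\sum_{\gamma\in Q}\gamma z$ is the transfer of a torsion class in $H_i(\SL_2(\cO_F),\Z)$, so it is killed by $c$. Thus $t$ acts on $cz$ as multiplication by $|Q|$, and $c(e|Q|)^{2g}z=0$. Since $|Q|\leq N^{3g}$, the exponent is at most $N^c$. \qed

\begin{thebibliography}{DHKZ}

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Boy]{Boy} P.~Boyer, \emph{Sur la torsion dans la cohomologie des vari\'et\'es de Shimura de Kottwitz--Harris--Taylor}, J. Inst. Math. Jussieu 18 (2019).

\bibitem[CE12]{CE12} F.~Calegari and M.~Emerton, \emph{Completed cohomology---a survey}, in: Non-abelian fundamental groups and Iwasawa theory, Cambridge Univ. Press, 2012.

\bibitem[CE16]{CE16} F.~Calegari and M.~Emerton, \emph{Homological stability for completed homology}, Math. Ann. 364 (2016).

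\bibitem[CS]{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

\bibitem[CT]{CT} A.~Caraiani and M.~Tamiozzo, \emph{On the \'etale cohomology of Hilbert modular varieties with torsion coefficients}, Compos. Math. 159 (2023); arXiv:2107.10081.

\bibitem[DHKZ]{DHKZ} P.~Daniels, P.~van Hoften, D.~Kim and M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem[Del]{Del} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[Dim]{Dim} M.~Dimitrov, \emph{On Ihara's lemma for Hilbert modular varieties}, Compos. Math. 145 (2009).

\bibitem[Eme]{Eme} M.~Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).

\bibitem[FS]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

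\bibitem[Fre]{Fre} E.~Freitag, \emph{Hilbert modular forms}, Springer, 1990.

\bibitem[GoKo]{GoKo} W.~Goldring and J.-S.~Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. 217 (2019).

\bibitem[GK]{GK} E.~Goren and P.~Kassaei, \emph{Canonical subgroups over Hilbert modular varieties}, J. reine angew. Math. 670 (2012).

\bibitem[GO]{GO} E.~Goren and F.~Oort, \emph{Stratifications of Hilbert modular varieties}, J. Algebraic Geom. 9 (2000).

\bibitem[HL]{HL} L.~Hamann and S.~Y.~Lee, \emph{Torsion vanishing for some Shimura varieties}, arXiv:2309.08705.

\bibitem[HKN]{HKN} A.~Huber, G.~Kings and N.~Naumann, \emph{Some complements to the Lazard isomorphism}, Compos. Math. 147 (2011).

\bibitem[Hub93]{Hub93} R.~Huber, \emph{Continuous valuations}, Math. Z. 212 (1993).

\bibitem[Hub96]{Hub} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

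\bibitem[Iha]{Iha} Y.~Ihara, \emph{On modular curves over finite fields}, in: Discrete subgroups of Lie groups and applications to moduli, Oxford Univ. Press, 1975.

\bibitem[Ill]{Ill} L.~Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).

\bibitem[JP]{JP} Y.~Jiang and L.~Pan, \emph{Plectic Lie algebra action on Hilbert modular varieties}, arXiv:2609.34465.

\bibitem[Kim]{Kim} D.~Kim, \emph{Uniqueness and functoriality of Igusa stacks}, arXiv:2504.15542.

\bibitem[LP]{LP} K.-W.~Lan and L.~Pan, \emph{Some vanishing results for the rational completed cohomology of Shimura varieties}, arXiv:2603.27932.

\bibitem[LS]{LS} K.-W.~Lan and B.~Stroh, \emph{Nearby cycles of automorphic \'etale sheaves}, Compos. Math. 154 (2018).

\bibitem[Laz]{Laz} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).

\bibitem[LH]{LH} S.~D.~Li-Huerta, \emph{The plectic conjecture over local fields}, preprint.

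\bibitem[NS]{NS} J.~Nekov\'a\v r and A.~Scholl, \emph{Introduction to plectic cohomology}, Contemp. Math. 664 (2016).

\bibitem[Pan]{Pan} L.~Pan, \emph{Completed cohomology of Hilbert modular varieties below middle degree}, arXiv:2609.27310.

\bibitem[Pap]{Pap} G.~Pappas, \emph{Arithmetic models for Hilbert modular varieties}, Compos. Math. 98 (1995).

\bibitem[Sch]{Sch} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. 92 (1970).

\bibitem[Str]{Str} M.~Strauch, \emph{Geometrically connected components of Lubin--Tate deformation spaces with level structures}, Pure Appl. Math. Q. 4 (2008).

\bibitem[YZ]{YZ} X.~Yang and X.~Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv:2505.04329.

\bibitem[Zha]{Zha} M.~Zhang, \emph{A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties}, arXiv:2309.05152.

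\end{thebibliography}

\end{document}
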